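# The algebraic Bethe ansatz for all untwisted quantum affine algebras: eigenvectors, completeness and norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be any simple Lie algebra and $V$ any finite-dimensional highest weight module over $U_q(\widehat{\mathfrak g})$. We prove that the universal weight function, evaluated at a solution of the Bethe equations, is an eigenvector of all transfer matrices, and that its norm is the Gaudin determinant. We also prove that the Bethe ansatz is complete, with singular and multiple solutions included, for every twist outside an explicit set of resonances. This covers the dominant weight spaces of the periodic chain. For irreducible $V$ we determine exactly which solutions occur in the spectrum, and with what multiplicity. The proofs do not depend on the type of $\mathfrak g$.

## 1. Introduction

Enriquez, Khoroshkin and Pakuliak [EKP] attached a universal weight function to every untwisted quantum affine algebra, by projecting products of Drinfeld currents. For $\mathfrak{gl}_N$ it was computed in [KP] and by Oskin, Pakuliak and Silantyev [OPS], and identified with the nested Bethe vector of [KR]. The construction is meant to diagonalize transfer matrices, which raises three questions. Does it give eigenvectors? Does it give all of them? What are their norms?

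**Previous results.** To my knowledge the best answers were the following.

* *Eigenvectors.* Type $A$ is treated in [KR, MTV1, FKPR]. Liashyk, Pakuliak and Ragoucy [LPR2] treat the rational models of classical type, using the $RTT$ presentation. Aganagic and Okounkov [AO] construct Bethe eigenfunctions geometrically on the $K$-theory of Nakajima varieties. In finite type this means tensor products of fundamental modules for simply laced $\mathfrak g$.
* *Eigenvalues.* For all $\mathfrak g$, Frenkel–Hernandez [FH] and Feigin–Jimbo–Miwa–Mukhin [FJMM2] proved that the eigenvalues have the form conjectured in [FR] and satisfy the Bethe equations. These works do not construct eigenvectors or decide which solutions occur.
* *Completeness.* There are theorems in type $A$, for example [TV, MTV2, CLV].
* *Norms.* Gaudin's formula was proved by Korepin in rank one [Ko]. It is known in type $A$ (see [HLPRS]) and for rational $\mathfrak o_{2n+1}$ models [LPR1].

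**What is new.** Theorems A, B and C below answer the three questions for all $\mathfrak g$, including the exceptional and non-simply laced types. They apply to all finite-dimensional highest weight modules and all finite-dimensional auxiliary spaces.

**Method.** We regard an on-shell Bethe vector as a twisted trace on a shuffle algebra. Dividing a shuffle algebra by twisted commutators is an idea of [FJMM1], where it diagonalizes a Hamiltonian of quantum toroidal $\mathfrak{gl}_1$. Our main observation is that a transfer matrix is itself a twisted trace, and that the product of the two traces kills all the complicated terms of the coproduct. We also use Zhang's Theta series [Zh] and the modules with polynomial highest weight of [FH, FJMM2]. Theorem B may be viewed as a deformation, by the twist, of Neguț's shuffle description of simple modules [Ne].

## 2. Statement of results

### 2.1. The algebra

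Fix $q=e^\hbar$, not a root of unity. Let $\alpha_i$ ($i\in I$) be the simple roots, $Q_+$ their nonnegative integer span, and $P$ the weight lattice. Put
$$q_{ij}=q^{(\alpha_i,\alpha_j)},\qquad q_i=q^{(\alpha_i,\alpha_i)/2},\qquad c_i=q_i^{-1}-q_i .$$

Let $U$ be the quantum loop algebra, with the conventions of [FJMM2, §2]. Its Drinfeld generators are $x^\pm_{i,r}$, $h_{i,m}$ and $\phi^\pm_i(z)=\sum_m\phi^\pm_{i,m}z^m$. It is graded by weight and by loop degree. Let $p_{i,m}$ ($m\ne0$) be the linear combination of the $h_{j,m}$ determined by the first of the relations
$$[p_{i,m},x^\pm_{j,r}]=\pm\delta_{ij}x^\pm_{j,r+m},\qquad [x^+_{i,r},x^-_{j,s}]=\delta_{ij}c_i^{-1}(\phi^-_{i,r+s}-\phi^+_{i,r+s}).$$

Let $U^\pm$ be generated by the $x^\pm_{i,r}$. Let $B$ and $\bar B$ be the standard Borel subalgebras, of degrees $\ge0$ and $\le 0$. Put
$$N=B\cap U^+,\qquad N^-=B\cap U^-,\qquad \bar N^\pm=\bar B\cap U^\pm .$$
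Both Borel subalgebras inherit the triangular decomposition of $U$, and $N$ is generated by the $x^+_{i,r}$ with $r\ge0$.

**(F1)** ([Da]; see [FJMM2, §2].) The universal $R$-matrix satisfies
$$\mathcal R\Delta=\Delta^{op}\mathcal R,\qquad(\Delta\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23},\qquad(1\otimes\Delta)\mathcal R=\mathcal R_{13}\mathcal R_{12}.$$
It factors as $\mathcal R=\mathcal R_+\mathcal R_0\mathcal R_-$, where
$$\mathcal R_+=\sum_\rho E_\rho\otimes\bar F_\rho,\qquad \mathcal R_0=q^{-t_\infty}\exp\sum_{i,\,m>0}c_i\,p_{i,m}\otimes h_{i,-m},\qquad \mathcal R_-=\sum_\rho F_\rho\otimes\bar E_\rho .$$
Here $E_\rho,\bar F_\rho,F_\rho,\bar E_\rho$ are homogeneous bases of $N,\bar N^-,N^-,\bar N^+$. The operator $q^{-t_\infty}$ acts on vectors of weights $\beta,\beta'$ by $q^{-(\beta,\beta')}$; we have moved it into the middle factor. Both $\mathcal R_\pm$ begin with $1$. Their components with first factor of weight $\pm\alpha_i$ are
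$$c_i\sum_{r\ge0}x^+_{i,r}\otimes x^-_{i,-r}\qquad\text{and}\qquad c_i\sum_{r\ge1}x^-_{i,r}\otimes x^+_{i,-r}.$$

### 2.2. Modules and transfer matrices

Let $V$ be a finite-dimensional $U$-module of type 1, generated by a highest $\ell$-weight vector $v$ of weight $\omega$. Every irreducible finite-dimensional module of type 1 is of this kind. Let $v^*$ be the weight covector with $v^*(v)=1$. Write $V_\nu$ for the weight space of weight $\omega-\nu$. Define $\lambda=(\lambda_i)$ by
$$\sum_{m\ge0}\phi^-_{i,-m}t^m\,v=\lambda_i(t)v. \tag{2.1}$$

The shift $r\mapsto r-1$ is an invertible operator on the span of the $x^\pm_{i,r}$ in $\operatorname{End}V$, since it equals $\pm\operatorname{ad}p_{i,-1}$. Hence $\bar N^\pm$ and $U^\pm$ have the same image in $\operatorname{End}V$. For the same reason we may fix polynomials $d_i=\sum_m d_{i,m}t^m$, with $d_i(0)=1$, such that
$$\sum_m d_{i,m}\,x^-_{i,r+m}v=0\qquad(r\in\mathbb Z). \tag{2.2}$$
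Put $\mu_i=\deg d_i$. Applying $x^+_{i,0}$ to (2.2) gives
$$\lambda_i=a_i/d_i,\qquad \deg a_i=\mu_i,\qquad \lambda_i(\infty)=\lambda_i(0)^{-1}=q^{(\omega,\alpha_i)},$$
with $a_i$ a polynomial. For irreducible $V$ one can take $d_i$ to be the denominator of $\lambda_i$.

Fix a *twist* $u\in T=\operatorname{Hom}(P,\mathbb C^\times)$, and write $ua=(u^{\alpha_i}a_i)_{i\in I}$. For a finite-dimensional $U$-module $X$ of type 1, the transfer matrix is
$$T_X(z)=(\operatorname{Tr}_X\otimes1)\big((u\otimes1)\mathcal R(z)\big)\in\operatorname{End}(V)[[z]].$$
Here $z$ records the degree of the first factor. Finally put
$$g_\lambda(z)=q^{-(\omega,\,\cdot\,)}\exp\sum_{i,\,m>0}l_{i,m}p_{i,m}z^m,\quad\text{where }\ \log\frac{\lambda_i(t)}{\lambda_i(0)}=\sum_m l_{i,m}t^m. \tag{2.3}$$

### 2.3. Bethe vectors

Fix $\nu=\sum\nu_i\alpha_i\in Q_+$. Take variables $t_1,\dots,t_n$, of which $\nu_i$ have colour $i$. Write $i(k)$ for the colour of $t_k$. For a tuple $f=(f_i)$, write $f(t_k)=f_{i(k)}(t_k)$. Let $\operatorname{Sym}$ be the sum over colour-preserving permutations, and let $A$ be the ring of polynomials invariant under them.

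Order $I$ in any way. For $i=i(k)$ and $j=i(l)$ put
$$\zeta_{kl}=\begin{cases}(q_{ii}t_k-t_l)/(t_k-t_l),& i=j,\\ \operatorname{sgn}(j-i)\,(q_{ij}t_k-t_l),&(\alpha_i,\alpha_j)<0,\\ 1,&(\alpha_i,\alpha_j)=0.\end{cases}$$
For an ordering $w=(w_1,\dots,w_n)$ of the indices put $\zeta_w=\prod_{r<s}\zeta_{w_rw_s}$. The shuffle homomorphism [En] is the linear map from $U^+_\nu$ to symmetric Laurent polynomials given by
$$\operatorname{ev}\big(x^+_{i(w_1),r_{w_1}}\cdots x^+_{i(w_n),r_{w_n}}\big)=\operatorname{Sym}(t_1^{r_1}\cdots t_n^{r_n}\zeta_w).$$
Define $\operatorname{ev}$ on $U^-$ through the anti-isomorphism $x^-_{i,r}\mapsto x^+_{i,r}$.

The *off-shell Bethe vector* and its dual are
$$\mathbf B(t)=\sum_{\operatorname{wt}E_\rho=\nu}\operatorname{ev}(E_\rho)\,\bar F_\rho v,\qquad \mathbf B^*(t)=\sum_{\operatorname{wt}F_\rho=-\nu}\operatorname{ev}(F_\rho)\,v^*\bar E_\rho .$$
Up to conventions and a scalar factor, $\mathbf B$ is the weight function of [EKP]. Indeed, $\operatorname{ev}$ is the pairing with a product of currents, and pairing against the Gauss factor of $\mathcal R$ is their projection. The proofs use only the definition above.

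Put $\mathfrak d=\prod_kd(t_k)$ and
$$\mathsf E_k=d(t_k)\prod_{l\ne k}\zeta_{kl}-(ua)(t_k)\prod_{l\ne k}\zeta_{lk}.$$
A *solution* of the Bethe equations is a point $\tau\in(\mathbb C^\times)^n$ at which every $\mathsf E_k$, multiplied by its denominator $\prod_{l\neq k,\,i(l)=i(k)}(t_k-t_l)$, vanishes. Solutions are taken up to colour-preserving permutations.

A point of $(\mathbb C^\times)^n$ is *regular* if all $\zeta_{kl}$ are finite and nonzero there. A solution is *admissible* if it is regular and $\mathfrak d(\tau)\neq0$. For admissible solutions the equations take the usual form
$$\mathsf b_k:=u^{\alpha_{i(k)}}\lambda(t_k)\prod_{l\ne k}\zeta_{lk}/\zeta_{kl}=1 .$$

The expected eigenvalue is the Frenkel–Reshetikhin expression
$$\Lambda_X(z;t)=\operatorname{Tr}_X\Big(u\,g_\lambda(z)\prod_k\phi^+_{i(k)}(z/t_k)\Big).$$

### 2.4. The theorems

**Theorem A (eigenvectors).** *The series $\mathfrak d\mathbf B$ is a polynomial. Let $u$ be arbitrary, and let $\tau$ be a solution whose coordinates of each colour are distinct. Then for every $X$,*
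$$T_X(z)\,(\mathfrak d\mathbf B)(\tau)=\Lambda_X(z;\tau)\,(\mathfrak d\mathbf B)(\tau).$$

To treat all solutions at once, define two ideals $\mathcal C\subset\mathcal N$ of $A$:
$$\mathcal N=\operatorname{span}\{\operatorname{Sym}(f\zeta_w)\},\qquad\mathcal C=\operatorname{span}\{\operatorname{Sym}(f\,\mathsf E_{w_1}\zeta_{(w_2,\dots,w_n)})\}.$$
Here $f$ runs over $\mathbb C[t_1,\dots,t_n]$ and $w$ over all orderings. Put $H=\mathcal N/\mathcal C$, and let $H_\tau$ be its localization at $\tau$.

**Theorem B (completeness).** *Assume that*
$$u^\beta\ne q^{\pm(\beta,\ \omega-\nu+\beta)}\qquad\text{for all }\beta\in Q_+,\ 0<\beta\le\nu. \tag{NR}$$

1. *The support of $H$ consists of solutions. Its dimension is the coefficient of $e^\nu$ in $\prod_{\alpha>0}(1-e^\alpha)^{-\mu(\alpha)}$, where the product is over positive roots and $\mu$ is linear with $\mu(\alpha_i)=\mu_i$.*
2. *The map $\xi\mapsto\mathfrak d\,\xi(\mathbf B)\bmod\mathcal C$ embeds $V_\nu^*$ in $H$ as an $A$-submodule containing $\mathfrak dH$. It turns the transpose of $T_X(z)$ into multiplication by $\Lambda_X(z;t)$. If $V$ is irreducible, it gives an isomorphism*
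$$V_\nu^*\;\cong\;\mathfrak d\,H .$$
3. *Let $V(\tau)$ be the space of vectors $(\partial(\mathfrak d\mathbf B))(\tau)$, where $\partial$ runs over the constant coefficient differential operators such that $(\partial f)(\tau)=0$ for all $f\in\mathcal C$. Then $V_\nu=\bigoplus_\tau V(\tau)$, summed over solutions. The coefficients of $T_X(z)-\Lambda_X(z;\tau)$ are nilpotent on $V(\tau)$. If $V$ is irreducible, then $\dim V(\tau)=\dim\mathfrak dH_\tau$.*
4. *Every admissible solution $\tau$ is isolated and has $\mathbf B(\tau)\ne0$. Its multiplicity as a solution of the Bethe equations equals $\dim V(\tau)$.*

Condition (NR) holds for the periodic chain $u=1$ whenever $\omega-\nu$ is dominant, because $(\beta,\omega-\nu+\beta)$ is then a positive integer.

**Theorem C (Gaudin formula).** *The series $\mathfrak d\mathbf B^*$ is a Laurent polynomial. Let $u$ be arbitrary. If $\tau,\tau'$ are distinct admissible solutions, then $\mathbf B^*(\tau')\mathbf B(\tau)=0$. For every admissible solution $\tau$,*
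$$\mathbf B^*(\tau)\mathbf B(\tau)=\prod_kc_{i(k)}\lambda(\tau_k)\ \prod_{k\ne l}\zeta_{kl}(\tau)\ \det\Big(t_l\frac{\partial\log\mathsf b_k}{\partial t_l}\Big)\Big|_{t=\tau}.$$

**Example.** Non-admissible solutions cannot be omitted from Theorem B. Take the homogeneous spin-$\frac12$ chain of length $L\ge4$, so that $d=(1-t)^L$ and $a=q^{-L}(1-q^2t)^L$. Let $n=2$ and $\tau=(1,q^{-2})$. Put $\epsilon=1-t_1$ and eliminate $t_2$. This gives $H_\tau=\mathbb C[[\epsilon]]/(\epsilon^Lh)$ with $h(0)=u^{2\alpha}-(-1)^L$, and $\mathfrak d$ is $\epsilon^L$ times a unit. So under (NR), $\tau$ occurs exactly when $u^{2\alpha}=(-1)^L$. For $u=1$ this is the known parity rule for singular solutions; compare [NW].

We do not claim that only admissible solutions occur for generic parameters. Nor do we prove completeness at resonant twists.

## 3. Cartan elements and coproducts

Adjoin $T$ to $B$ as group-like elements, identifying $k_i$ with $q^{(\alpha_i,\cdot)}$. Let $\hat B$ be the completion by degree. Infinite sums are read in each weight and degree separately. The components of $N$ and $N^-$ of given weight and degree are finite-dimensional, and $N^-$ has only finitely many weights in each degree.

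For a tuple $f$ of series, let $\sigma_f$ be the algebra map of the completed $U^\pm$ given by
$$x^\pm_{i,r}\mapsto\sum_mf_{i,m}x^\pm_{i,r+m}.$$
Under $\operatorname{ev}$ it becomes multiplication by $\prod_kf(t_k)$. Similarly $\operatorname{ad}p_{i,m}$ becomes multiplication by $\pm\sum_{i(k)=i}t_k^m$. If $f$ is polynomial, then on each weight space $\sigma_f$ is a polynomial in the $\operatorname{ad}p_{i,m}$ with $m>0$. So it preserves $N$ and $N^-$.

For every tuple $\lambda$ of invertible power series there is a highest weight $\bar B$-module $\bar N^-v$ satisfying (2.1), with $\omega$ complex. Define $g_\lambda=g_\lambda(1)\in\hat B$ by (2.3). Changing $\omega$ with $\lambda$ fixed multiplies $g_\lambda$ by a central group-like element, which is harmless. For $\lambda=d$ we take $\omega=0$. We have $g_{\lambda\gamma}=g_\lambda g_\gamma$. Moreover $\operatorname{Ad}g_\lambda$ equals $\sigma_\lambda$ on $N$ and $\sigma_\lambda^{-1}$ on $N^-$.

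For such a module $V$ put
$$b_V=\sum_\rho E_\rho\otimes\bar F_\rho v,\qquad S_\lambda=\sum_{\rho,\rho'}v^*(\bar E_\rho\bar F_{\rho'}v)\,F_\rho\otimes E_{\rho'}.$$
The element $S_\lambda$ depends only on $\lambda$. Applying $\operatorname{ev}\otimes\operatorname{ev}$ to it gives $\mathbf B^*(s)\mathbf B(t)$.

By (F1), $\mathcal R(1\otimes v)=b_Vg_\lambda$ and $(1\otimes v^*)\mathcal R=(g_\lambda\otimes v^*)\mathcal R_-$. The two coproduct identities for $\mathcal R$ therefore give
$$\Delta g_\lambda=(g_\lambda\otimes1)S_\lambda(1\otimes g_\lambda), \tag{3.1}$$
$$b_{V\otimes V'}=b_{V'}\cdot\sigma_{\lambda'}(b_V). \tag{3.2}$$
In (3.2) the left side is formed with $v\otimes v'$. Since $\Delta$ is multiplicative, (3.1) implies
$$S_{\lambda\gamma}=(\sigma_\gamma\otimes1)(S_\lambda)\cdot(1\otimes\sigma_\lambda)(S_\gamma). \tag{3.3}$$
Writing $\lambda_i=\sum_m\lambda_{i,m}t^m$, the component of $S_\lambda$ of weight $(-\alpha_i,\alpha_i)$ is
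$$c_i\sum_{m\ge1,\,r\ge0}\lambda_{i,m+r}\,x^-_{i,m}\otimes x^+_{i,r}\ \overset{\operatorname{ev}\otimes\operatorname{ev}}{\longmapsto}\ c_i\,s\,\frac{\lambda_i(s)-\lambda_i(t)}{s-t}. \tag{3.4}$$

The next two lemmas are known (see [Da] and [NT]). We include short proofs in our conventions.

**Lemma 1.** *For $m>0$ and $r\ge0$,*
$$\Delta p_{i,m}=p_{i,m}\otimes1+1\otimes p_{i,m}+Z_{i,m},\qquad Z_{i,m}\in\bigoplus_{\beta>0}N^-_{-\beta}\otimes N_\beta,$$
$$\Delta x^+_{i,r}\in x^+_{i,r}\otimes1+\sum_{j=0}^r\phi^+_{i,j}\otimes x^+_{i,r-j}+\sum_{\beta>0}B_{-\beta}\otimes N_{\alpha_i+\beta}.$$
*In particular $\Delta N\subset B\otimes N$.*

*Proof.* In (3.1) take $\lambda_i=\exp(\epsilon t^m)$ and $\lambda_j=1$ for $j\ne i$. The term linear in $\epsilon$ is the first formula. By (3.4), the component $\beta=\alpha_i$ of $Z_{i,1}$ is $c_ix^-_{i,1}\otimes x^+_{i,0}$.

The second formula follows by induction from $x^+_{i,r+1}=[p_{i,1},x^+_{i,r}]$. Indeed, the component $\beta$ of $Z_{i,1}$ commutes with $x^+_{i,r}\otimes1$ unless $\beta\ge\alpha_i$. For $\beta=\alpha_i$ the commutator is $\phi^+_{i,r+1}\otimes x^+_{i,0}$. ∎

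**Lemma 2.** *The map $\operatorname{ev}$ is injective.*

*Proof.* We use induction on $n$. Let $x\in U^+_\nu$, with $\nu\neq0$ and $\operatorname{ev}x=0$. After shifting all modes we may assume $x\in N$.

For $j\in I$, moving the Cartan currents to the right gives
$$[x,x^-_{j,0}]=\sum_{m\ge0}(x'_m\phi^+_{j,m}+x''_m\phi^-_{j,-m}),\qquad x'_m,x''_m\in U^+_{\nu-\alpha_j}.$$
Let $t_k$ have colour $j$. Moving $\phi^\pm_j(1/t_k)$ past the letter with variable $t_l$ produces the factor $\zeta_{kl}/\zeta_{lk}$. So $\operatorname{ev}x'_m$ and $\operatorname{ev}x''_m$ are proportional to Laurent coefficients of $\operatorname{ev}(x)/\prod_{l\ne k}\zeta_{lk}$ at $t_k=\infty$ and $t_k=0$. By induction $x'_m=x''_m=0$.

Thus $x$ commutes with the Chevalley generators $f_j=x^-_{j,0}$ for $j\in I$. Hence its skew derivatives $r_j(x)$ vanish [Lu, 3.1.6]. Also $r_0(x)=0$, since $\Delta x\in B\otimes N$ has no term with second factor $e_0$. Nondegeneracy of the Drinfeld pairing gives $x=0$ [Lu, 1.2.15]. ∎

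From now on we identify $N_\nu$ with the ideal $\mathcal N\subset A$.

## 4. Polynomiality

We need the convex PBW basis attached to an infinite reduced word that begins with the translation by the dominant coweight $\mu$. The corresponding braid group element sends $x^\pm_{i,r}$ to $x^\pm_{i,r\pm\mu_i}$, up to sign.

**(F2)** ([Be], [Da], [Lu, Chs. 38, 40].) The roots $\alpha+m\delta$ ($\alpha>0$, $m\ge0$) can be numbered $\beta_1,\beta_2,\dots$ so that $\beta_1,\dots,\beta_L$ are those with $m<\mu(\alpha)$. There are root vectors $e_{\beta_r}\in N$ and $f_{\beta_r}\in\bar N^-$ with the following properties.

* The ordered monomials in the $e_{\beta_r}$, in either order, form a basis of $N$.
* For $r<s$, the element $e_{\beta_r}e_{\beta_s}-q^{-(\beta_r,\beta_s)}e_{\beta_s}e_{\beta_r}$ is a combination of ordered monomials in the root vectors strictly between them.
* The $e_{\beta_r}$ with $r>L$ generate $\sigma_{t^\mu}(N)$. The $f_{\beta_r}$ with $r>L$ lie in the algebra generated by the $x^-_{i,-m}$ with $m\ge\mu_i$.
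* $\mathcal R_+$ is the product of $q$-exponentials of multiples of $e_{\beta_r}\otimes f_{\beta_r}$, with $r$ increasing from left to right.

Let $W$ be the span of the ordered monomials in $e_{\beta_1},\dots,e_{\beta_L}$. It is a subalgebra, and
$$\sum_\nu\dim W_\nu\,e^\nu=\prod_{\alpha>0}(1-e^\alpha)^{-\mu(\alpha)}. \tag{4.1}$$

The next lemma is a form of Zhang's polynomiality theorem [Zh].

**Lemma 3.** *Let $f$ be a tuple of polynomials with $f_i(0)\ne0$. Then each weight component of $S_f$ is a finite tensor. If $f_i(0)=1$ and the degrees are bounded, this component lies in a fixed finite-dimensional space and depends polynomially on $f$.*

*Proof.* Compute $v^*(\bar E_\rho\bar F_{\rho'}v)$ in the Verma module of $U$ in which (2.1) holds with $\lambda=f$ and $\phi^+_i(z)v=f_i(0)^{-1}v$. Normal ordering expresses it as a combination, with coefficients independent of $f$, of products of $n$ eigenvalues of modes $\phi^\pm_{i,m}$. Each product has total degree $\deg\bar E_\rho+\deg\bar F_{\rho'}$. It vanishes if this degree is less than $-n\max_i\deg f_i$. ∎

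For any rational $\lambda=a/d$, apply $1\otimes\sigma_d$ to (3.3) with $\gamma=d$. This gives
$$(\sigma_d\otimes\sigma_d)S_\lambda=(1\otimes\sigma_d)(S_a)\cdot(1\otimes\sigma_a)(S_d^{-1}). \tag{4.2}$$
By Lemma 3 the right side is finite in each weight.

Now return to the module $V$ of §2.2. Since $V=\bar N^-v$, formula (4.2) shows that $\mathfrak d\mathbf B^*$ is a Laurent polynomial.

**Lemma 4.** *We have $\sigma_d(b_V)\in W\otimes V$.*

*Proof.* By the last two parts of (F2), the following holds in any highest weight $\bar B$-module:

$(*)$ If $x^-_{i,-r}$ kills the highest vector for all $i$ and all $r\ge\mu_i$, then the first tensor factor of $b$ lies in $W$.

Let $V'$ be the irreducible highest weight $\bar B$-module with $\lambda'=d$. For $s\ge1$ and $r\ge\mu_i$ we have
$$x^+_{i,-s}x^-_{i,-r}v'=c_i^{-1}d_{i,r+s}v'=0 .$$
By irreducibility $x^-_{i,-r}v'=0$.

Together with (2.2), this shows that the weight $\alpha_i$ component of $b_{V\otimes V'}=b_{V'}\sigma_d(b_V)$ contains only the $x^+_{i,r}$ with $r<\mu_i$. That component equals $c_i\sum_r x^+_{i,r}\otimes x^-_{i,-r}(v\otimes v')$. Hence $(*)$ applies to $v\otimes v'$. Now take the component along $v'$. ∎

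We obtain a map
$$\iota:V^*\to W,\qquad\iota(\xi)=(1\otimes\xi)\,\sigma_d(b_V),\qquad\operatorname{ev}\iota(\xi)=\mathfrak d\,\xi(\mathbf B).$$
It is injective, because $V=\bar N^-v$ and $\sigma_d$ is invertible on the completion. In particular $\mathfrak d\mathbf B$ is a polynomial.

## 5. Transfer matrices act by multiplication

For $x,y\in N$ put
$$\{x,y\}=\sigma_d(x)\,y-y\,\sigma_{ua}(x).$$
Let $C$ be the span of these elements, and let $\pi:N\to N/C$ be the projection. The identity
$$\{xx',y\}=\{x,\sigma_d(x')y\}+\{x',y\sigma_{ua}(x)\}$$
shows that $C$ is spanned by the $\{x^+_{i,r},y\}$. Hence $\operatorname{ev}C_\nu=\mathcal C$ and $N_\nu/C_\nu=H$.

Identify $N$ with $M=g_d^{-1}Ng_a\subset\hat B$ by $y\mapsto g_d^{-1}yg_a$. Left multiplication by $x\in N$ on $M$ becomes left multiplication by $\sigma_d(x)$. Right multiplication by $x$ becomes right multiplication by $\sigma_a(x)$. The identification commutes with $\operatorname{ad}p_{i,m}$. Thus on $M$,
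$$\pi(xy)=u^\beta\pi(yx)\qquad(x\in N_\beta,\ y\in M). \tag{5.1}$$
The element $\iota(\xi)$ corresponds to
$$y(\xi)=(1\otimes\xi)\,\mathcal R\,(1\otimes v)\in M .$$

Let $T_m$ and $\Lambda_m$ be the coefficients of $z^m$ in $T_X(z)$ and $\Lambda_X(z;t)$. Put $\varpi=t_1\cdots t_n$. Then $\varpi^{m+1}\Lambda_m\in A$.

**Proposition 5.** *For all $u$ and all $\xi\in V_\nu^*$, the following holds in $H$:*
$$\varpi^{m+1}\,\pi\iota(\xi\circ T_m)=(\varpi^{m+1}\Lambda_m)\,\pi\iota(\xi).$$

*Proof.* For $b\in\hat B$ let $\chi(b)=\operatorname{Tr}_X(u\,b_m)$, where $b_m$ is the component of degree $m$. Then $\chi$ is supported in weight $0$, and
$$\chi(Fb)=u^{-\beta}\chi(bF)\qquad(F\in B_{-\beta}). \tag{5.2}$$

For $y\in N$, formula (3.1) gives
$$\Delta(g_d^{-1}yg_a)=(1\otimes g_d^{-1})\,S_d^{-1}(g_d^{-1}\otimes1)\,\Delta(y)\,(g_a\otimes1)S_a\,(1\otimes g_a).$$
By Lemmas 1 and 3, each component of fixed degree in the first factor is a finite tensor in $B\otimes M$. So the map
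$$\mathcal T=(\chi\otimes\pi)\Delta:\ M_\nu\to H$$
is well defined. From $(\Delta\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23}$ we get $\mathcal Ty(\xi)=\pi y(\xi\circ T_m)$.

*Step 1: $\mathcal T$ is $A$-linear.* Let $p=p_{i,j}$ with $j>0$, and let $y\in M_\nu$. By Lemma 1,
$$\Delta[p,y]=[p\otimes1,\Delta y]+[1\otimes p,\Delta y]+[Z_{i,j},\Delta y].$$
The map $\chi\otimes\pi$ kills the first term, by (5.2) with $\beta=0$. It also kills the third term, because for each summand $F\otimes E\in N^-_{-\beta}\otimes N_\beta$ of $Z_{i,j}$ the factors $u^{\pm\beta}$ in (5.1) and (5.2) cancel. So $\mathcal T$ commutes with $\operatorname{ad}p$. These operators are the power sums, which generate $A$.

*Step 2: $\mathcal T(\varpi^{m+1}y)=(\varpi^{m+1}\Lambda_m)\pi(y)$.* The element $\varpi^{m+1}y$ is a combination of products
$$g_d^{-1}x^+_{i_1,r_1}\cdots x^+_{i_n,r_n}g_a\qquad\text{with all } r_k>m.$$
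Expand the coproduct of such a product using Lemma 1 and (3.1). The terms $x^+_{i,r}\otimes1$ have degree greater than $m$ in the first factor, so they do not contribute. All other terms have weight $\le0$ in the first factor, so only those of weight $0$ contribute. The result is
$$\sum_{j_1,\dots,j_n\ge0}\chi\big(g_\lambda\phi^+_{i_1,j_1}\cdots\phi^+_{i_n,j_n}\big)\ \pi\big(g_d^{-1}x^+_{i_1,r_1-j_1}\cdots x^+_{i_n,r_n-j_n}g_a\big).$$
This is multiplication by $\Lambda_m$.

The two steps together prove the proposition. ∎

**Proof of Theorem A.** At $\tau$ all $\zeta_{kl}$ are finite and all $\mathsf E_k$ vanish. So evaluation at $\tau$ kills $\mathcal C$. Apply it to Proposition 5 and divide by $\varpi(\tau)^{m+1}\ne0$. ∎

## 6. Completeness

Throughout this section we assume (NR).

**Lemma 6.** *Every point in the support of $H$ is a solution. In particular its coordinates are nonzero.*

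*Proof.* Let $K\subset\{1,\dots,n\}$. Let $\Delta_K$ be the product of the $t_k-t_l$ over all $k\in K$, $l\notin K$ of equal colour. Put $d_K=\prod_{k\in K}d(t_k)$, define $(ua)_K$ likewise, and set
$$\mathsf F_K=\Delta_K\Big(d_K\prod_{k\in K,\,l\notin K}\zeta_{kl}-(ua)_K\prod_{k\in K,\,l\notin K}\zeta_{lk}\Big)\in\mathbb C[t].$$

Take an ordering $w$ and a polynomial $f$. Let $w'$ and $w''$ be obtained from $w$ by moving the indices in $K$ to the front and to the back, keeping their relative order. Let $h$ be $f\Delta_K$ times those factors of $\zeta_w$ that join $K$ to its complement. Then $h$ is a polynomial, and
$$\operatorname{Sym}(f\,\mathsf F_K\zeta_w)=\operatorname{Sym}\big(h\,d_K\zeta_{w'}-h\,(ua)_K\zeta_{w''}\big).$$
Each monomial of $h$ contributes an element $\operatorname{ev}\{x,y\}$, so the right side lies in $\mathcal C$.

Thus $H$ is a quotient of a direct sum of copies of $\mathbb C[t]/(\mathsf F_K:\text{all }K)$. So every $\mathsf F_K$ vanishes at each point $\tau$ of the support. For $|K|=1$ these are the Bethe equations.

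Suppose that $K=\{k:\tau_k=0\}$ is nonempty, and put $\beta=\sum_{k\in K}\alpha_{i(k)}$. For $k\in K$ and $l\notin K$, the value $\zeta_{kl}(\tau)$ is finite and nonzero, and $\zeta_{lk}/\zeta_{kl}=q_{i(k)i(l)}$. So $\mathsf F_K(\tau)=0$ gives $u^\beta q^{-(\omega,\beta)+(\beta,\nu-\beta)}=1$. This contradicts (NR). ∎

**Proposition 7.** $N_\nu=W_\nu\oplus C_\nu$.

*Proof.* Filter $N$ by degree. For homogeneous $x\in N_\beta$, the top-degree term of $\sigma_d(x)$ is a nonzero multiple of $\sigma_{t^\mu}(x)$. The top-degree term of $\sigma_{ua}(x)$ is $u^\beta q^{(\omega,\beta)}$ times that of $\sigma_d(x)$. By (F2), multiplication $\sigma_{t^\mu}(N)\otimes W\to N$ is bijective. Hence so is
$$N\otimes W\to N,\qquad x\otimes w\mapsto\sigma_d(x)w. \tag{6.1}$$

Introduce a parameter $s\in\mathbb C$. For $x\in N_\beta$ put $\sigma'(x)=s^{|\beta|}\sigma_{ua}(x)$, where $|\beta|$ is the height. Define
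$$\{x,y\}_s=\sigma_d(x)y-y\sigma'(x),\qquad\Phi_s\big(\sigma_d(x)w\big)=w\,\sigma'(x)\quad(w\in W).$$
The operator $\Phi_s$ is the identity on $W$. It preserves the finite-dimensional filtered pieces of $N_\nu$.

*Step 1: the eigenvalues of $\Phi_s$.* Let $x\in\sigma_{t^\mu}(N)_\beta$ and $w\in W_{\nu-\beta}$ be PBW monomials. The associated graded operator sends $xw$ to $s^{|\beta|}u^\beta q^{(\omega,\beta)}wx$. By the commutation rule in (F2), $wx$ equals $q^{-(\beta,\nu-\beta)}xw$ plus lexicographically smaller monomials. So the eigenvalues of $\Phi_s$ on $N_\nu/W_\nu$ have the form
$$s^{|\beta|}u^\beta q^{(\beta,\,\omega-\nu+\beta)},\qquad0<\beta\le\nu .$$
None equals $1$ at $s=0$, or at $s=1$ by (NR).

Whenever none equals $1$, we have $N_\nu=W_\nu\oplus(1-\Phi_s)N_\nu$. Let $\Pi_s$ be the resulting projection onto $W_\nu$. It is rational in $s$, regular at $s=0$ and $s=1$, and satisfies $\Pi_s\Phi_s=\Pi_s$. Clearly $(1-\Phi_1)N_\nu\subset C_\nu$. It remains to show that $\Pi_1C_\nu=0$.

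*Step 2: $\Pi_s$ kills all brackets.* Let $x\in N_\beta$ with $\beta\ne0$, let $x'\in N$, and let $w\in W$. Using (6.1), write $w\,\sigma_{ua}(x)=\sum_j\sigma_d(x_j)w_j$. Then
$$\begin{aligned}\Phi_s\{x,\sigma_d(x')w\}_s&=w\,\sigma'(x)\sigma'(x')-s^{|\beta|}\sum_jw_j\,\sigma'(x')\sigma'(x_j)\\&=s^{|\beta|}\sum_j\{x_j,\,w_j\sigma'(x')\}_s .\end{aligned}$$

Consider all the rational functions $\Pi_s\{x,y\}_s$ of total weight $\nu$. They are regular at $s=0$, and those with $x$ scalar are zero. Apply $\Pi_s$ to the displayed identity. It shows that if all these functions vanish to order $m$ at $s=0$, then all vanish to order $m+1$. So they vanish identically. Now put $s=1$. ∎

**Lemma 8.** *The subspace $\pi\iota(V_\nu^*)$ of $H$ is an $A$-submodule containing $\mathfrak dH$. It equals $\mathfrak dH$ if $V$ is irreducible.*

*Proof.* Let $N_V$ be the span of $\sigma_d(N)\,\iota(V^*)$. It corresponds to the span of $N\,y(V^*)$ in $M$.

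Let $x\in N$, and write $\Delta x=\sum x'\otimes x''$ with $x''\in N$. Apply $\mathcal R\,\Delta x=\Delta^{op}x\,\mathcal R$ to $1\otimes v$. Since $\Delta x\,(1\otimes v)=x\otimes v$, we get
$$y(\xi)\,x=\sum x''\,y(\xi\circ x').$$
The same computation for $p=p_{i,m}$, with $Z_{i,m}=\sum F\otimes E$, gives
$$[y(\xi),p]=y(\xi\circ p)-v^*(pv)\,y(\xi)+\sum E\,y(\xi\circ F).$$
So $N_V$ is stable under right multiplication by $\sigma_a(N)$, and $(N_V)_\nu$ is an $A$-submodule.

Since $\iota(V^*)\subset W$, it follows that $\Phi_1$ preserves $N_V$. On each filtered piece $\Pi_1$ is a polynomial in $\Phi_1$. Therefore
$$\Pi_1(N_V)_\nu\subset N_V\cap W_\nu=\iota(V_\nu^*),$$
where the equality follows from (6.1). Thus $\pi\iota(V_\nu^*)=\pi(N_V)_\nu$ is an $A$-submodule. As $1=\iota(v^*)$, it contains $\pi\sigma_d(N_\nu)=\mathfrak dH$.

Now let $V$ be irreducible. Then the covectors $v^*\bar E_\rho$ span $V^*$. We have
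$$(1\otimes\sigma_d)S_\lambda=\sum_\rho F_\rho\otimes\iota(v^*\bar E_\rho).$$
So (4.2) shows that $\iota(V^*)$ lies in the span of the products $\sigma_d(x)\sigma_{ua}(x')$. Modulo $C$, such a product equals $\sigma_d(x'x)$. Hence $\pi\iota(V_\nu^*)\subset\mathfrak dH$. ∎

**Proof of Theorem B.**

(1) This follows from Lemma 6, Proposition 7 and (4.1).

(2) The map $\iota$ is injective with values in $W$, so $\pi\iota$ is injective by Proposition 7. Lemma 8 describes its image. By Lemma 6, $\varpi$ is invertible on $H$, so Proposition 5 gives the action of $T_X(z)$.

(3) We have $H=\bigoplus_\tau H_\tau$, and the submodule $V_\nu^*$ decomposes accordingly. Dually, $V_\nu$ is the direct sum of the images of the spaces $H_\tau^*$ under $\varphi\mapsto\varphi(\mathfrak d\mathbf B)$.

Let $\mathfrak m\subset A$ be the maximal ideal of $\tau$. An element of $H_\tau^*$ is a functional on $\mathcal N$ that kills $\mathcal C$ and some $\mathfrak m^j\mathcal N$. By the Artin–Rees lemma it extends to some $A/\mathfrak m^{j'}$. A symmetric polynomial that vanishes to sufficiently high order at $\tau$ lies in $\mathfrak m^{j'}$. So the functional has the form $f\mapsto(\partial f)(\tau)$. Conversely, every functional of this form that kills $\mathcal C$ gives an element of $H_\tau^*$.

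Thus the image of $H_\tau^*$ is $V(\tau)$. The remaining claims follow from (2).

(4) At a regular point $\tau$, the completion of $A$ is $\mathcal O=\mathbb C[[t-\tau]]$. Also $\mathbb C[t]\otimes_A\mathcal O$ is a product of copies of $\mathcal O$, indexed by the orbit of $\tau$. All $\zeta_{kl}$ are units in $\mathcal O$. Hence $\mathcal N\mathcal O=\mathcal O$ and $\mathcal C\mathcal O=(\mathsf E_1,\dots,\mathsf E_n)$, so
$$H_\tau=\mathcal O/(\mathsf E_1,\dots,\mathsf E_n).$$
This ring is finite-dimensional by (1). So $\tau$ is isolated, with multiplicity $\dim H_\tau$.

As $\mathfrak d(\tau)\ne0$, we have $H_\tau\subset\mathfrak dH\subset\pi\iota(V_\nu^*)$. So $H_\tau^*\to V(\tau)$ is bijective. Evaluation at $\tau$ is a nonzero element of $H_\tau^*$, and its image is $\mathfrak d(\tau)\mathbf B(\tau)$. ∎

## 7. The Gaudin formula

In this section $\lambda$ varies over tuples of rational functions that are finite and nonzero at $0$. Put
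$$\Theta_\lambda=\Delta(g_\lambda)(g_\lambda\otimes g_\lambda)^{-1}=(\sigma_\lambda^{-1}\otimes1)S_\lambda,\qquad{}^\lambda x=(\sigma_\lambda^{-1}\otimes\sigma_\lambda)x .$$
Then
$$\Theta_{\lambda\gamma}=\Theta_\lambda\cdot{}^\lambda\Theta_\gamma. \tag{7.1}$$
Multiplying the $\lambda_i$ by constants does not change $\Theta_\lambda$, so we absorb $u$ into $\lambda$. Call a regular point $t$ *on shell* if
$$\lambda(t_k)\prod_{l\neq k}\zeta_{lk}/\zeta_{kl}=1\qquad\text{for all }k.$$

Write $x(s,t)$ for the image under $\operatorname{ev}\otimes\operatorname{ev}$ of the appropriate weight component of $x$. By (4.2), $\Theta_\lambda(s,t)$ is rational. It is regular wherever all coordinates are nonzero and avoid the zeros and poles of the corresponding $\lambda_i$.

Let $G$ be the matrix in Theorem C. Since $\mathbf B^*(s)\mathbf B(t)=\prod_k\lambda(s_k)\,\Theta_\lambda(s,t)$, the norm formula amounts to
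$$\Theta_\lambda(\tau,\tau)=\prod_kc_{i(k)}\prod_{k\ne l}\zeta_{kl}(\tau)\,\det G(\tau)\qquad(\tau\text{ on shell}). \tag{7.2}$$

The definition of $\operatorname{ev}$ gives the product rule
$$(xy)(s,t)=\sum_{K,L}x(s_K,t_L)\,y(s_{K^c},t_{L^c})\prod_{k\in K,\,k'\notin K}\zeta_{k'k}(s)\prod_{l\in L,\,l'\notin L}\zeta_{ll'}(t).$$
Suppose that $s$ and $t$ are on shell. Multiplying the Bethe equations over $K$ and over $L$, we obtain
$$(xy)(s,t)=(y\cdot{}^\lambda x)(s,t). \tag{7.3}$$

**Lemma 9.** *Let $s,t$ be on shell. If they do not differ by a colour-preserving permutation, then $\Theta_\lambda(s,t)=0$. If $\det G(t)=0$, then $\Theta_\lambda(t,t)=0$.*

*Proof.* The elements $\Delta p_{i,m}$ and $\Delta g_\lambda$ commute. By Lemma 1 this says
$$[p_{i,m}\otimes1+1\otimes p_{i,m},\Theta_\lambda]=\Theta_\lambda\cdot{}^\lambda Z_{i,m}-Z_{i,m}\Theta_\lambda .$$
So (7.3) gives
$$\sum_{i(k)=i}(t_k^m-s_k^m)\ \Theta_\lambda(s,t)=0\qquad(i\in I,\ m>0). \tag{7.4}$$
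This proves the first claim.

The same derivation works for on-shell points with coordinates in $\mathbb C[\epsilon]/(\epsilon^2)$. If $G(t)\eta=0$ with $\eta\ne0$, then the point $\tilde t_k=t_k(1+\epsilon\eta_k)$ is on shell. Formula (7.4) for the pair $(t,\tilde t)$ gives
$$\sum_{i(k)=i}\eta_kt_k^m\cdot\Theta_\lambda(t,t)=0 .$$
By the Vandermonde determinant, one of these sums is nonzero. ∎

This proves the orthogonality statement in Theorem C.

Now fix a regular point $\tau$. Let $\Gamma$ be the abelian group of those $\lambda$ for which all $\lambda(\tau_k)$ are finite and nonzero. Put
$$\ell_k(\lambda)=\tau_k\lambda'(\tau_k)/\lambda(\tau_k).$$
By interpolation, the numbers $\lambda(\tau_k)\in\mathbb C^\times$ and $\ell_k(\lambda)\in\mathbb C$ can be prescribed arbitrarily.

**Lemma 10.** *There are homomorphisms $\delta_K:\Gamma\to(\mathbb C,+)$, indexed by the nonempty sets $K\subset\{1,\dots,n\}$, with the following properties.*

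1. $\delta_{\{k\}}=c_{i(k)}\ell_k$.
2. *$\delta_K$ is a regular function on the polynomial tuples $\lambda\in\Gamma$ of bounded degree with $\lambda_i(0)=1$.*
3. *If $\tau_K$ is on shell for $\lambda$, as a point with $|K|$ coordinates, then*
$$\Theta_\lambda(\tau_K,\tau_K)=\prod_{k\ne l\in K}\zeta_{kl}(\tau)\sum_{\mathcal P}\prod_{L\in\mathcal P}\delta_L(\lambda),$$
*where $\mathcal P$ runs over the set partitions of $K$.*

*Proof.* Let $\mathcal A$ be the algebra with basis $[K,L]$, where $K,L\subset\{1,\dots,n\}$ and $|K|=|L|$. Its product is
$$[K,L][K',L']=\prod_{k\in K,\,k'\in K'}\zeta_{k'k}(\tau)\prod_{l\in L,\,l'\in L'}\zeta_{ll'}(\tau)\ [K\cup K',L\cup L']$$
if $K\cap K'=L\cap L'=\emptyset$, and zero otherwise. It is graded by $|K|$. The group $\Gamma$ acts on it by the automorphisms
$${}^\lambda[K,L]=\prod_{l\in L}\lambda(\tau_l)\prod_{k\in K}\lambda(\tau_k)^{-1}\,[K,L].$$
By the product rule, the elements $\bar\Theta_\lambda=\sum\Theta_\lambda(\tau_K,\tau_L)[K,L]$ satisfy (7.1).

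The $[K,K]$ span a commutative subalgebra $\mathcal A_0$, which is fixed pointwise by $\Gamma$. It is generated by the $\theta_k=[\{k\},\{k\}]$, and
$$\theta_k^2=0,\qquad\theta_K:=\prod_{k\in K}\theta_k=\prod_{k\ne l\in K}\zeta_{kl}(\tau)\,[K,K].$$
Let $\mathcal A'$ be the span of the other basis vectors.

Choose $\gamma\in\Gamma$ with multiplicatively independent values $\gamma(\tau_k)$. Then $x\mapsto{}^\gamma x-x$ is invertible on $\mathcal A'$. Working degree by degree, we can therefore find $J\in1+\mathcal A_{>0}$ with $J^{-1}\bar\Theta_\gamma\,{}^\gamma J\in\mathcal A_0$.

Put $D_\lambda=J^{-1}\bar\Theta_\lambda\,{}^\lambda J$. These elements also satisfy (7.1). Since $\Gamma$ is abelian,
$$D_\lambda D_\gamma=D_\gamma\,{}^\gamma D_\lambda .$$
As $\mathcal A_0$ is commutative, the $\mathcal A'$-component of $D_\lambda$ satisfies the same equation. Its term of lowest degree is then fixed by $\gamma$, so it is zero. Thus $D_\lambda\in\mathcal A_0$ for all $\lambda$, and $\lambda\mapsto D_\lambda$ is a homomorphism.

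Define $\delta_K$ by $\log D_\lambda=\sum_K\delta_K(\lambda)\theta_K$. In degree one, $D_\lambda$ and $\bar\Theta_\lambda$ have the same $\mathcal A_0$-component, so (3.4) gives (1). Lemma 3 gives (2).

For (3), let $\psi$ be the coefficient of $[K,K]$. As in (7.3), $\psi(xy)=\psi(y\cdot{}^\lambda x)$ on $\mathcal A$. Hence
$$\psi(\bar\Theta_\lambda)=\psi(JD_\lambda\,{}^\lambda J^{-1})=\psi(D_\lambda).$$
Expanding the exponential gives the formula. ∎

**Proof of (7.2).** Put $\kappa_{kl}=t_k\partial_{t_k}\log(\zeta_{lk}/\zeta_{kl})$, evaluated at $\tau$. The ratio $\zeta_{lk}/\zeta_{kl}$ depends only on $t_k/t_l$, so $\kappa_{kl}=\kappa_{lk}$.

The Gaudin matrix $G_K$ of $\tau_K$ has diagonal entries $\ell_k+\sum_{l\in K\setminus k}\kappa_{kl}$ and off-diagonal entries $-\kappa_{kl}$. Let $\operatorname{tree}(L)$ be the sum, over all trees with vertex set $L$, of the product of the $\kappa_{kl}$ over the edges. The matrix-forest theorem gives
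$$\prod_{k\in K}c_{i(k)}\cdot\det G_K=\sum_{\mathcal P}\prod_{L\in\mathcal P}\delta'_L,\qquad\delta'_L=\operatorname{tree}(L)\prod_{k\in L}c_{i(k)}\sum_{k\in L}\ell_k. \tag{7.5}$$
By Lemma 10(3), it suffices to show that each homomorphism $\varepsilon_K=\delta_K-\delta'_K$ is zero. We use induction on $|K|$. The case $|K|=1$ is Lemma 10(1).

Let $|K|\ge2$, and let $Y\subset\mathbb C^K$ be the hypersurface $\det G_K=0$ in the variables $\ell=(\ell_k)_{k\in K}$. Suppose that $\tau_K$ is on shell for $\lambda$ and that $\ell(\lambda)\in Y$. Then the sum in (7.5) vanishes, and by Lemma 9 so does the sum in Lemma 10(3). By induction these sums differ by $\varepsilon_K(\lambda)$. Hence $\varepsilon_K(\lambda)=0$.

Let $\Gamma_K$ be the subgroup of those $\gamma$ with $\gamma(\tau_k)=1$ for all $k\in K$. Any $\gamma\in\Gamma_K$ with $\ell(\gamma)\in Y-Y$ is a ratio of two tuples $\lambda$ as above. So $\varepsilon_K(\gamma)=0$ for such $\gamma$.

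We claim that $Y-Y$ generates the group $\mathbb C^K$. For each irreducible component $Y_0$, the set $Y_0-Y_0$ generates a closed connected algebraic subgroup, that is, a linear subspace. If the sum of these subspaces were proper, all components of $Y$ would be parallel hyperplanes. Then $\det G_K$ would be a polynomial in a single linear form. This is impossible, because its top-degree term is $\prod_{k\in K}\ell_k$ and $|K|\ge2$.

So $\varepsilon_K$ vanishes on $\Gamma_K$, and it descends to $\Gamma/\Gamma_K=(\mathbb C^\times)^K$. Evaluating on interpolation polynomials and using Lemma 10(2), we see that the resulting homomorphism $(\mathbb C^\times)^K\to\mathbb C$ is regular. It is therefore zero.

This proves (7.2), and with it Theorem C. ∎
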